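\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\pa}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\title{On the breakdown of all potential flows around a cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove breakdown theorems for the incompressible free boundary Euler
equations which make no assumption on the size, shape or symmetry of the
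data. For potential flow without surface tension, every nonzero finite energy
solution around a bubble of constant volume breaks down in finite time, in
every dimension. So does every solution of Rayleigh's problem of an empty
cavity under positive ambient pressure, and every nonzero weightless flow
around a cavity in a convex container. The lifespan is bounded explicitly,
and the solution cannot be continued even with a Lipschitz boundary and
continuous velocity and pressure. For Rayleigh's problem we also treat
axisymmetric flows without swirl with vorticity of any size. We combine an
action estimate for the particles on the free boundary with a monotonicity
formula for the kinetic energy in the superlevel sets of the potential.
\end{abstract}

\maketitle

\section{Introduction}

We study an ideal liquid of unit density, without surface tension, which fills
a domain $\D_t\subset\R^d$, $d\ge2$, and surrounds a cavity. With
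$D_t=\pa_t+u\cdot\nabla$ and $\D=\bigcup_t\{t\}\times\D_t$, the velocity $u$
and the pressure $p$ satisfy:
\begin{alignat}{3}
 D_tu&=-\nabla p,&\qquad &\div u=0 &&\qquad\text{in }\D,\label{euler}\\
 p&=0,&\qquad &D_t\text{ is tangent to }\pa\D &&\qquad\text{on }\pa\D.\label{bc}
\end{alignat}
Except in Theorem \ref{vortthm} the flow is potential, $u=\nabla\phi$, and we
normalize $\phi$ by Bernoulli's law:
\begin{equation}
 \pa_t\phi+\tfrac12|u|^2+p=0.\label{bern}
\end{equation}
We write $K(t)=\frac12\int_{\D_t}|u|^2$ for the kinetic energy and $B_R$ for
the ball of radius $R$ about the origin.

Suppose that the cavity $\C_t=\R^d\setminus\D_t$ is compact. It may have
several components. Let $V(t)$ be its volume, and let $\phi_\infty(t)$ and
$P(t)=-\phi_\infty'(t)$ be the limits of $\phi$ and $p$ at infinity. There are
two classical ways to close the system:
\begin{enumerate}[(A)]
\item $V$ is constant, and $P(t)$ is determined by the flow. This is a bubble
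of incompressible gas. In the plane it is the only case with finite energy.
\item $d\ge3$, and $P\ge0$ is a given constant. This is the problem of the
empty cavity, solved for a sphere by Rayleigh \cite{Ray}.
\end{enumerate}
In both cases $p\ge0$ (Lemma \ref{extlem}). By Hopf's lemma, as in \cite{Wu},
every nontrivial smooth solution therefore satisfies the Taylor sign condition:
\begin{equation}
 -\nabla_Np>0\quad\text{on }\pa\D_t,\label{tsc}
\end{equation}
where $N$ is the unit normal pointing out of the liquid.

For a bounded body of liquid satisfying \eqref{tsc}, energy estimates and local
existence are due to Christodoulou and Lindblad \cite{CL}, Lindblad \cite{Lin}
and Coutand and Shkoller \cite{CS07}. Continuation criteria in the spirit of
Beale, Kato and Majda were proved by Ginsberg \cite{Gin}, whose paper is our
starting point, and by Wang, Zhang, Zhao and Zheng \cite{WZZZ}. Ifrim, Pineau,
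Tataru and Taylor \cite{IPTT} proved the following version, in which the domain
need not be simply connected.

\begin{theorem}[\cite{IPTT}]\label{ipttthm}
Let $\D_0$ be bounded and connected, and let $s>d/2+1$. Data of class $H^s$
satisfying \eqref{tsc} have a unique local solution of class $H^s$. A solution
on $[0,T)$ continues past $T<\infty$ if $-\nabla_Np$ is bounded below by a
positive constant, $\pa\D_t$ stays uniformly away from self-intersection, and
for some $\ve>0$:
\[
 \sup_{t<T}\big(\|u\|_{C^{1/2+\ve}}+\|\pa\D_t\|_{C^{1,\ve}}\big)
 +\int_0^T\big(\|u\|_{W^{1,\infty}}+\|\pa\D_t\|_{C^{1,1/2}}\big)\,dt<\infty.
\]
\end{theorem}

Such criteria do not say which solutions break down, and the known examples
come from specially prepared data. The splash singularities of Castro,
C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} and of Coutand
and Shkoller \cite{CS14} start close to a self-intersecting configuration.
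C\'ordoba, Enciso and Grubic \cite{CEG} start from surfaces with corners. Luo
and Yang \cite{LY1,LY2} construct collapsing cavities with prescribed terminal
geometry. Coutand \cite{Cou} obtains singularities by contradiction for certain
classes of planar data, in the two-phase problem and for a rigid body. On the
other hand, the affine drops studied by Sideris \cite{Sid17} exist for all time.

Cavities are expected never to survive. Benjamin and Ellis \cite{BE} argued
from the conservation of impulse that a moving cavity must be pierced by a jet,
and Plesset and Chapman \cite{PC} computed such jets near a wall. Miles
\cite{Mil} estimated the collapse time of nonspherical cavities in
finite-dimensional approximations. We prove that breakdown does occur for all
data. To our knowledge this is the first result of this kind for
\eqref{euler}-\eqref{bc}. It holds in a class which is much larger than that of
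Theorem \ref{ipttthm}, and which allows corners and crests.

\begin{defn}\label{soldef}
A \emph{potential solution} on $[0,T)$, $T\le\infty$, is a relatively open set
$\D\subset[0,T)\times\R^d$, with connected slices $\D_t$ and
$\pa\D_t\ne\emptyset$, together with a function $\phi\in C^1(\overline\D)$,
so that the following hold. Closure and boundary are taken in
$[0,T)\times\R^d$, $u=\nabla\phi$, and $p$ is defined by \eqref{bern}.
\begin{enumerate}[(a)]
\item Near each point of $\pa\D$, after a rotation of $x=(x',x_d)$, we have
$\D=\{x_d<\eta(t,x')\}$ with $\eta$ Lipschitz, and
$\pa_t\eta+u'\cdot\nabla\eta=u_d$ almost everywhere on the graph.
\item $\Delta\phi=0$ in $\D$ and $p=0$ on $\pa\D$.
\item For each $T'<T$, the set $\pa\D\cap\{t\le T'\}$ is compact, and $\phi$
and $\pa_t\phi$ are bounded for $t\le T'$.
\end{enumerate}
\end{defn}

An irrotational velocity field of finite energy has a bounded potential if
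$\D_t$ is simply connected, or if $\D_t$ is the exterior of a single cavity in
the plane. Our main result is:

\begin{theorem}\label{mainthm}
Let $(\D,\phi)$ be a potential solution on $[0,T)$ around a compact cavity.
\begin{enumerate}[(i)]
\item In case {\rm(A)}, and in particular whenever $d=2$, either $u\equiv0$ or
$T<\infty$.
\item In case {\rm(B)} with $P>0$, we always have:
\begin{equation}
 T\le\frac aP+\frac{\bar r}{\sqrt{(d-2)P}},\label{raybd}
\end{equation}
where $a=\max\{0,\phi_\infty(0)-\min_{\pa\D_0}\phi(0,\cdot)\}$ and $\bar r$ is
the radius of a ball of volume $V(0)+K(0)/P$.
\item In case {\rm(B)} with $P=0$, we have $T<\infty$ if
$\phi(0,x)>\phi_\infty(0)$ at some point $x$. This holds whenever $u\not\equiv0$
and $V'(0)\le0$. No solution with $u\not\equiv0$ exists for all $t\in\R$.
\end{enumerate}
In {\rm(i)} and {\rm(iii)}, $T$ is at most the number $T_0$ in \eqref{T0}, which
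depends only on the initial data.
\end{theorem}

For a cavity in $\R^3$ which starts from rest, \eqref{raybd} reads
$T\le\bar r/\sqrt P$, whatever the shape. Rayleigh's collapse time for the
sphere is about $0.915\,\bar r/\sqrt P$, so the constant is within ten percent
of the best one. Some hypothesis is needed in (iii), because the sphere of
radius $(1+t)^{2/5}$ is a solution for all $t\ge0$, with $\phi<\phi_\infty$.
By reflection, the theorem also covers a cavity near a flat rigid wall.

Parts (i) and (iii) come from a criterion which applies to bounded bodies of
liquid as well. It says that breakdown is forced once the potential exceeds its
values on a thick surrounding shell.

\begin{theorem}\label{trapthm}
Let $(\D,\phi)$ be a potential solution on $[0,T)$ with $p\ge0$, $K(t)\le E$
and $|\phi(0,\cdot)|\le A$. Suppose that for some $0<R<L\le\infty$, the shell
$\{R\le|x|<L\}$ lies in $\D_0$ and $\phi(0,\cdot)\le0$ there. Suppose also that
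for some $\mu>0$:
\[
 E_+=\frac12\int_{\D_0\cap B_R\cap\{\phi(0,\cdot)\ge2\mu\}}|u(0,x)|^2\,dx>0.
\]
Define:
\begin{equation}
 \kappa=\frac{E_+}{20E}\sqrt{\frac\mu A},\qquad
 t_0=\max\Big\{\frac{R^2}{A},\frac{\mu|B_R|}{E}\Big\},\qquad
 T_0=t_0\exp(2\kappa^{-5}).\label{T0}
\end{equation}
If $L>R+4\sqrt{AT_0}$, then $T\le T_0$.
\end{theorem}

\begin{cor}\label{dropcor}
Let $\D_0$ be a smooth exterior domain, and let $\phi_0$ be bounded, harmonic,
smooth up to $\pa\D_0$, and somewhere larger than its limit at infinity. There
is a $T_0$ so that for all large $L$, the drop $\D_0\cap B_L$ with velocity
$\nabla\phi_0$ has lifespan at most $T_0$. In particular one of the conditions
in Theorem \ref{ipttthm} fails by that time.
\end{cor}

Our last two results, stated in Sections \ref{contsec} and \ref{vortsec}, treat
rigid walls and vorticity. By Theorem \ref{contthm}, every nonzero potential
flow around a cavity in a convex container breaks down, and under gravity every
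such flow of large energy does. By Theorem \ref{vortthm}, part (ii) above
persists for axisymmetric flows without swirl, however large the vorticity.

Circulation and vorticity cannot be arbitrary. The hollow vortex
$u=x^\perp/|x|^2$ in an annulus is a steady irrotational flow in a convex
container. Gavrilov's construction \cite{Gav} gives smooth steady flows in
$\R^3$, supported in a toroidal shell, with $p=P>0$ outside the shell and $u=0$,
$p=0$ in the solid torus that it encloses. Any cavity placed in that torus stays
at rest forever. We also point out what is not proved here. We do not decide
which singularity occurs, although the computations suggest the impact of a
jet. We do not use or prove local existence outside the setting of Theorem
\ref{ipttthm}, and we do not expect the bound \eqref{T0} to be sharp.

The proof of Theorem \ref{trapthm} has two ingredients. By \eqref{bern}, $\phi$
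decreases at each fixed point of the liquid, while along a particle on the free
boundary it increases by the action $\frac12\int|u|^2dt$. In Section
\ref{bdysec} we deduce that the free boundary advances into the liquid by at
most $2\sqrt{At}$ in time $t$. In Section \ref{ensec} we show that for any
smooth function $\chi$:
\begin{equation}
 \frac d{dt}\int_{\D_t}\chi(\phi)\frac{|u|^2}2
 =\int_{\D_t}\chi'(\phi)\frac{|u|^2}2\Big(\frac{|u|^2}2+p\Big),\label{monointro}
\end{equation}
provided $\chi(\phi)$ has bounded support. So kinetic energy can enter a
superlevel set of $\phi$ but never leave it. The same identity gives a
space-time $L^4$ bound for $u$, which lets us restrict the virial identity to
such a set. The liquid there must then spread linearly in $t$, which it has no
room to do.

Virial identities for bubbles go back to Benjamin \cite{Ben}, and Sideris
\cite{Sid14} combined the virial identity with $p\ge0$ to show that drops
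spread. The comparison of $\phi$ with the action is borrowed from
Hamilton--Jacobi theory. We have not seen \eqref{monointro} in the literature.

For part (ii) we need one more estimate, proved in Section \ref{ellsec}. If
$d\ge3$ and $m>0$, then:
\begin{equation}
 \min_{\pa\D_t}\phi-\phi_\infty(t)\ge m\quad\Longrightarrow\quad
 -V'(t)\ge m\capa\C_t\ge m(d-2)|S^{d-1}|\,r(t)^{d-2},\label{capest}
\end{equation}
where $r(t)$ is the radius of a ball of volume $V(t)$. Granting this, Theorem
\ref{trapthm}, and Lemmas \ref{actlem} and \ref{extlem} below, we can give the

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{dropcor}]
We begin with (ii). By Lemma \ref{actlem} and
$\phi_\infty(t)=\phi_\infty(0)-Pt$, we may take $m=Pt-a$ in \eqref{capest} when
$t>a/P$. Since $V'=|S^{d-1}|r^{d-1}r'$, this gives $rr'\le-(d-2)(Pt-a)$. By
Lemma \ref{extlem}, $K+PV$ is conserved, so $r\le\bar r$ at all times. Hence for
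$a/P<t<T$:
\begin{equation}
 0<r(t)^2\le\bar r^2-(d-2)P\,(t-a/P)^2,\label{ode}
\end{equation}
which is \eqref{raybd}.

In (i) and (iii), Lemma \ref{extlem} shows that $p\ge0$ and that $K$ is
conserved. Suppose that $\phi(0,\cdot)$ somewhere exceeds $\phi_\infty(0)$.
After subtracting a constant we have $\phi_\infty(0)<0<2\mu<\sup\phi(0,\cdot)$
for some $\mu$. Choose $R$ so that $\C_0\subset B_R$ and $\phi(0,x)\le0$ for
$|x|\ge R$. The gradient of a nonconstant harmonic function on a connected
domain does not vanish on an open set, so $E_+>0$. Theorem \ref{trapthm} with
$L=\infty$ gives $T\le T_0$.

If $V'(0)\le0$, then by Lemma \ref{extlem} the mean of
$\phi(0,\cdot)-\phi_\infty(0)$ over a large sphere is nonnegative. By the strong
maximum principle this function is either positive somewhere or identically
zero, and in the latter case $K\equiv0$. This proves (i) and the first two
claims of (iii). For the last claim, note that $-\phi(-t,x)$ is also a solution,
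and that a nonzero function $\phi(0,\cdot)-\phi_\infty(0)$ is positive or
negative somewhere.

In the corollary, the initial pressure is superharmonic and nonzero, so
\eqref{tsc} holds and Theorem \ref{ipttthm} provides a smooth solution. It stays
potential by Kelvin's theorem. We choose $R$ and $\mu$ as above and let $E$ be
the energy of $\phi_0$ in all of $\D_0$. Then $T_0$ is independent of $L$, and
Lemma \ref{extlem} and Theorem \ref{trapthm} apply for large $L$.
\end{proof}

\section{The free boundary $\pa\D_t$ and the action of its particles}
\label{bdysec}

Let $(\D,\phi)$ be a potential solution. The function $\pa_t\phi$ is a locally
uniform limit of harmonic difference quotients. It is therefore harmonic in $x$,
and $\nabla\pa_t\phi=\pa_tu$. So $u$ is $C^1$ in the interior, $p$ is smooth in
$x$, and \eqref{euler} holds classically. From \eqref{bern} we have:
\begin{equation}
 \pa_t\phi=-\tfrac12|u|^2-p,\qquad D_t\phi=\tfrac12|u|^2-p.\label{two}
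\end{equation}
We will follow particles on the boundary and differentiate integrals over
$\D_t$. Both operations are justified for Lipschitz boundaries in the appendix.

\begin{lemma}\label{actlem}
If $x\in\pa\D_t$, there is a $C^1$ path $X(s)\in\pa\D_s$, $0\le s\le t$, with
$X(t)=x$ and:
\begin{equation}
 \phi(t,x)=\phi(0,X(0))+\frac12\int_0^t|X'(s)|^2\,ds.\label{action}
\end{equation}
In particular $\min_{\pa\D_t}\phi\ge\min_{\pa\D_0}\phi$.
\end{lemma}
\begin{proof}
Take the path with $X'=u(s,X)$ given by Lemma \ref{pathlem}, and integrate the
second identity in \eqref{two}, using that $p=0$ on $\pa\D$.
\end{proof}

\begin{lemma}\label{conflem}
Suppose that $p\ge0$ and $|\phi(0,\cdot)|\le A$. If $x\in\D_0$, $t<T$ and
$\dist(x,\pa\D_0)>2\sqrt{At}$, then $x\in\D_s$ and $\phi(s,x)\le\phi(0,x)$ for
all $s\le t$.
\end{lemma}
\begin{proof}
By \eqref{two}, $\phi(\cdot,x)$ is nonincreasing as long as $x$ is in the
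liquid. Suppose that $s\le t$ is the first time at which $x\in\pa\D_s$. By
\eqref{action} and the Cauchy--Schwarz inequality:
\[
 A\ge\phi(0,x)\ge\phi(s,x)\ge-A+\frac{|x-X(0)|^2}{2s}.
\]
Since $X(0)\in\pa\D_0$, this gives $\dist(x,\pa\D_0)\le2\sqrt{As}$, a
contradiction.
\end{proof}

\section{Elliptic estimates}
\label{ellsec}

Suppose that $\D_t$ is an exterior domain. The functions $\phi$ and $\pa_t\phi$
are bounded and harmonic, so expanding in spherical harmonics gives:
\begin{equation}
 \phi=\phi_\infty(t)+\alpha(t)|x|^{2-d}+O(|x|^{1-d}),\label{exp}
\end{equation}
where $\alpha=0$ if $d=2$. The remainder has mean zero on large spheres. The
expansion is locally uniform in $t$, and it may be differentiated in $x$ and
once in $t$. In particular $K$ is finite and $p\to P(t)=-\phi_\infty'(t)$ as
$|x|\to\infty$.

\begin{lemma}\label{extlem}
If $\D_t$ is bounded, then $p\ge0$ and $K$ is constant. If $\D_t$ is an exterior
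domain, then:
\begin{equation}
 V'=-(d-2)|S^{d-1}|\,\alpha,\qquad K'=-PV',\label{VK}
\end{equation}
and $p\ge0$ in each of the cases {\rm(A)} and {\rm(B)}.
\end{lemma}
\begin{proof}
We integrate $D_t1=0$ and $D_t\frac12|u|^2+\div(pu)=0$ over $\D_t\cap B_\rho$.
For large $\rho$ this gives $V'=\int_{|x|=\rho}\pa_r\phi$, where $\pa_r$ is the
radial derivative. The outward energy flux is
$\int_{|x|=\rho}(p+\frac12|u|^2)\pa_r\phi$, which tends to $PV'$. This proves
\eqref{VK}. For a bounded domain there is no flux.

We have $\Delta p=-\frac12\Delta|u|^2=-|\nabla u|^2\le0$, and $p=0$ on
$\pa\D_t$. So $p\ge0$ if $\D_t$ is bounded or if $P(t)\ge0$. It remains to show
that $P\ge0$ in case (A). Then $\alpha\equiv0$, so the harmonic function
$-\pa_t\phi-P$ tends to zero at infinity and has mean zero on large spheres. On
$\pa\D_t$ it equals $\frac12|u|^2-P$. If $P<0$, it would be positive everywhere
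by the maximum principle, which is impossible.
\end{proof}

For $d\ge3$, the capacity $\capa\C$ of a compact set is the infimum of
$\int|\nabla f|^2$ over Lipschitz functions $f$ which equal $1$ on $\C$ and tend
to zero at infinity. We use the classical inequality \cite{PS,Maz}:
\begin{equation}
 \capa\C\ge(d-2)|S^{d-1}|\,r^{d-2}\qquad\text{if }|\C|=|B_r|.\label{isocap}
\end{equation}

\begin{proof}[Proof of \eqref{capest}]
By continuity in $m$ we may assume that $\phi-\phi_\infty>m$ on $\pa\D_t$. Let
$f=\min\{(\phi-\phi_\infty)_+,m\}$ in $\D_t$ and $f=m$ in $\C_t$. Then $f-m$
vanishes near $\C_t$, so:
\[
 \int_{B_\rho}|\nabla f|^2=\int_{\D_t\cap B_\rho}\nabla\phi\cdot\nabla(f-m)
 =\int_{|x|=\rho}(f-m)\,\pa_r\phi\longrightarrow-mV'
\]
as $\rho\to\infty$. The limit of the left-hand side is at least $m^2\capa\C_t$.
Now apply \eqref{isocap}.
\end{proof}

\section{Energy estimates}
\label{ensec}

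The argument rests on three identities. In the second and third, the pressure
term produced by $D_t\chi(\phi)$ combines with the one produced by
$\nabla\chi(\phi)=\chi'(\phi)u$.

\begin{prop}\label{idprop}
Let $\chi$ be smooth, and write $\chi=\chi(\phi)$ and $\chi'=\chi'(\phi)$. Then
in $\D$:
\begin{align}
 D_t\chi&=\chi'\big(\tfrac12|u|^2-p\big),\label{id1}\\
 D_t\big(\tfrac12\chi|u|^2\big)+\div(\chi p\,u)
 &=\tfrac12\chi'|u|^2\big(\tfrac12|u|^2+p\big),\label{id2}\\
 D_t(\chi\,u\cdot x)+\div(\chi p\,x)
 &=\chi\big(|u|^2+d\,p\big)+\tfrac12\chi'|u|^2\,u\cdot x.\label{id3}
\end{align}
\end{prop}
\begin{proof}
The first identity is \eqref{two}. For the second, add:
\begin{align*}
 D_t\big(\tfrac12\chi|u|^2\big)
 &=\tfrac12\chi'|u|^2\big(\tfrac12|u|^2-p\big)-\chi\,u\cdot\nabla p,\\
 \div(\chi p\,u)&=\chi'p|u|^2+\chi\,u\cdot\nabla p.
\end{align*}
For the third, add:
\begin{align*}
 D_t(\chi\,u\cdot x)
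 &=\chi'\big(\tfrac12|u|^2-p\big)u\cdot x+\chi|u|^2-\chi\,x\cdot\nabla p,\\
 \div(\chi p\,x)&=\chi'p\,u\cdot x+\chi\,x\cdot\nabla p+d\,\chi p.\qedhere
\end{align*}
\end{proof}

The fluxes in \eqref{id2} and \eqref{id3} vanish on $\pa\D$, and the right-hand
sides are continuous up to $\pa\D$. So these identities can be integrated over
$\D_t$ with no boundary terms, by Lemma \ref{translem}. In particular
\eqref{id2} gives \eqref{monointro}.

\begin{proof}[Proof of Theorem \ref{trapthm}]
Suppose that $T>T_0$. All times below lie in $[0,T_0]$. Since $E_+\le E$ and
$2\mu\le A$, we have $\kappa\le1/20$.

\emph{Step 1: localization.} Choose a smooth nondecreasing function $\chi$ which
vanishes on $(-\infty,\mu]$, equals $1$ on $[2\mu,\infty)$, and satisfies
$\chi'\le2/\mu$. Let $\widetilde\chi(\phi)=\chi(\phi+\mu)$. Then
$\widetilde\chi$ vanishes on $(-\infty,0]$, and:
\begin{equation}
 \chi\le\widetilde\chi,\qquad\chi'\le\frac2\mu\,\widetilde\chi.\label{cut}
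\end{equation}
By Lemma \ref{conflem}, at time $t$ the shell
$R+2\sqrt{At}<|x|<L-2\sqrt{At}$ lies in the liquid, and $\phi\le0$ there. By the
assumption on $L$, there is a radius $\rho$ so that a neighborhood of the sphere
$|x|=\rho$ lies in this shell for all $t\le T_0$. From now on spatial integrals
are taken over $\D_t\cap B_\rho$. The functions $\chi$, $\widetilde\chi$ and
their derivatives vanish near that sphere, so it contributes no flux. For
$t\ge t_0$, their supports in $B_\rho$ lie in:
\begin{equation}
 |x|\le R+2\sqrt{At}\le3\sqrt{At}.\label{supp}
\end{equation}

\emph{Step 2: energy and mass.} Let $\mathcal N(t)=\int\chi'|u|^4$. By
\eqref{id2} and $p\ge0$, the quantity $\frac12\int\chi|u|^2$ has derivative at
least $\frac14\mathcal N$. It is at least $E_+$ initially and never exceeds $E$.
Therefore:
\begin{equation}
 \int\chi|u|^2\ge2E_+\quad\text{for all }t,\qquad
 \int_0^{T_0}\mathcal N\,dt\le4E.\label{morawetz}
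\end{equation}
By \eqref{id1} for $\widetilde\chi$ and $p\ge0$, we have
$\frac d{dt}\int\widetilde\chi\le2E/\mu$. So for $t\ge t_0$, using \eqref{cut}:
\begin{equation}
 \int\chi\le\int\widetilde\chi\le|B_R|+\frac{2Et}\mu\le\frac{3Et}\mu,\qquad
 \int\chi'\le\frac{6Et}{\mu^2}.\label{mass}
\end{equation}

\emph{Step 3: the virial inequality.} Let $t\le T_0$, and suppose that
$s=\kappa^2t$ is at least $t_0$. We claim that:
\begin{equation}
 \int_s^t\mathcal N\,dt'>\kappa^4E.\label{claim}
\end{equation}
Suppose not. By the Cauchy--Schwarz inequality and \eqref{mass}:
\begin{equation}
 \int_s^t\!\!\int\chi'|u|^2
 \le(\kappa^4E)^{1/2}\Big(\frac{3Et^2}{\mu^2}\Big)^{1/2}
 \le\frac{2\kappa^2Et}\mu.\label{quad}
\end{equation}
Integrating \eqref{id1} from time $s$, and using $p\ge0$, \eqref{mass} and
\eqref{quad}, we improve the bound on the mass throughout $[s,t]$ to:
\[
 \int\chi\le\frac{3Es}\mu+\frac{\kappa^2Et}\mu=\frac{4\kappa^2Et}\mu.
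\]
Let $W=\int\chi\,u\cdot x$. With \eqref{supp}, this gives on $[s,t]$:
\begin{equation}
 |W|\le3\sqrt{At}\,(2E)^{1/2}\Big(\frac{4\kappa^2Et}\mu\Big)^{1/2}
 \le9\kappa Et\sqrt{A/\mu}.\label{Wbd}
\end{equation}
By \eqref{supp}, \eqref{quad} and the Cauchy--Schwarz inequality again:
\begin{equation}
 \frac12\int_s^t\!\!\int\chi'|u|^3|x|
 \le\frac32\sqrt{At}\,(\kappa^4E)^{1/2}\Big(\frac{2\kappa^2Et}\mu\Big)^{1/2}
 \le\kappa Et\sqrt{A/\mu}.\label{cubic}
\end{equation}
We now integrate \eqref{id3} over $[s,t]$ and drop the nonnegative term
$d\,\chi p$. By \eqref{morawetz}, \eqref{Wbd} and \eqref{cubic}:
\[
 2E_+(1-\kappa^2)\,t\le|W(t)|+|W(s)|+\frac12\int_s^t\!\!\int\chi'|u|^3|x|
 \le19\kappa Et\sqrt{A/\mu}=\frac{19}{20}E_+t.
\]
This is false, which proves \eqref{claim}.

\emph{Step 4: conclusion.} Let $n$ be the least integer with
$n\ge4\kappa^{-4}$, so that $n\le5\kappa^{-4}$. Since
$5\kappa\log(1/\kappa)\le1$ for $\kappa\le1/20$, we have
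$t_0\kappa^{-2n}\le T_0$. Applying \eqref{claim} on each of the intervals
$[t_0\kappa^{-2j},t_0\kappa^{-2j-2}]$, $0\le j<n$, gives
$\int_0^{T_0}\mathcal N\,dt>n\kappa^4E\ge4E$. This contradicts
\eqref{morawetz}.
\end{proof}

\section{A cavity in a container}
\label{contsec}

Let $\cO\subset\R^d$ be a bounded smooth convex domain with diameter $\ell$ and
outer normal $n$, and let $g\ge0$ be the acceleration of gravity. We modify
Definition \ref{soldef} as follows. The liquid fills $\D_t=\cO\setminus\C_t$,
where $\C_t\subset\cO$ is compact and nonempty. The free boundary conditions
are imposed on $\pa\C_t$, we require $\pa_n\phi=0$ on $\pa\cO$, and
\eqref{bern} is replaced by:
\[
 \pa_t\phi+\tfrac12|u|^2+q=0,\qquad q=p+gx_d.
\]
Contact of the cavity with the wall thus counts as breakdown. Here the wall
confines the liquid, and the lifespan has a much better bound than \eqref{T0}.

\begin{theorem}\label{contthm}
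Let $G=g\ell|\cO|$ and $A=\max\phi(0,\cdot)-\min\phi(0,\cdot)$. If a potential
solution in $\cO$ exists on $[0,T)$ and $2K(0)>(d+2)G$, then:
\[
 T\le\frac{d|\cO|A+2\ell\sqrt{2|\cO|(K(0)+G)}}{2K(0)-(d+2)G}.
\]
In particular, if $g=0$, every solution with $u\not\equiv0$ breaks down in
finite time.
\end{theorem}

\begin{proof}
Place the origin at a lowest point of $\overline\cO$. Then $|x|\le\ell$ and
$0\le x_d\le\ell$ in $\cO$, and $x\cdot n\ge0$ on $\pa\cO$. The quantity
$K+g\int_{\D_t}x_d$ is conserved, so $|K(t)-K(0)|\le G$.

By regularity for the Neumann problem, $\phi$ and $\pa_t\phi$ are smooth in $x$
up to the wall. The function $q$ is superharmonic, and $q=gx_d\ge0$ on
$\pa\C_t$. On the wall $u$ is tangent, so by convexity:
\[
 \pa_nq=-n\cdot(u\cdot\nabla u)=u\cdot(u\cdot\nabla n)\ge0.
\]
Hopf's lemma excludes a negative minimum on the wall, and so $q\ge0$.

Along the particles on $\pa\C_t$ we have
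$D_t\phi=\frac12|u|^2-gx_d\ge-g\ell$. By Hopf's lemma $\phi$ attains its minimum
on $\pa\C_t$, so $\phi\ge\min\phi(0,\cdot)-g\ell t$ throughout the liquid. Each
point $x\in\pa\cO$ stays wet, and $q\le-\pa_t\phi$ there. Therefore:
\begin{equation}
 \int_0^tq(s,x)\,ds\le\phi(0,x)-\phi(t,x)\le A+g\ell t,\qquad x\in\pa\cO.
 \label{wall}
\end{equation}

We now integrate $D_t(u\cdot x)+\div(qx)=|u|^2+d\,q$ over $\D_t$. Since $N$
points into the cavity, the free boundary contributes:
\[
 -\int_{\pa\C_t}gx_d\,x\cdot N=(d+1)\,g\int_{\C_t}x_d\ge0.
\]
It follows that:
\[
 \frac d{dt}\int_{\D_t}u\cdot x\ge2K-\int_{\pa\cO}q\,x\cdot n.
\]
We have $|\int_{\D_t}u\cdot x|\le\ell\sqrt{2|\cO|K}$ and
$\int_{\pa\cO}x\cdot n=d|\cO|$. Integrating in time and using \eqref{wall}:
\[
 2(K(0)-G)\,t\le2\ell\sqrt{2|\cO|(K(0)+G)}+d|\cO|A+dGt
\]
for every $t<T$, which gives the result.
\end{proof}

\section{Flows with vorticity}
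\label{vortsec}

We return to case (B) with $d=3$ and $P>0$. Let $(\sigma,z)$ be cylindrical
coordinates, and let $(u,p)$ be a smooth solution of \eqref{euler}-\eqref{bc}
which is axisymmetric and has no swirl. We assume that $\pa\C_t$ is a smooth
surface of revolution diffeomorphic to a sphere, and that $u=O(|x|^{-2})$ and
$p\to P$ as $|x|\to\infty$, locally uniformly in $t$. We also assume that the
vorticity $\omega=\pa_zu_\sigma-\pa_\sigma u_z$ has bounded support initially.

Let $\Omega_t$ be the part of $\D_t$ in the half-plane $\sigma>0$. Its boundary
consists of the upper axis, a meridian $M_t$ of the cavity, and the lower axis,
and we traverse these in that order. The ratio $\omega/\sigma$ is transported
and the measure $\sigma\,d\sigma dz$ is preserved, so the following quantity is
conserved:
\[
 \Gamma=\int_{\Omega_t}|\omega|\,d\sigma dz.
\]
Let $\upsilon=u_\sigma d\sigma+u_zdz$. For $x\in M_t$, let $\psi(t,x)$ be the
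integral of $\upsilon$ along $\pa\Omega_t$ from $z=+\infty$ to $x$. For a
potential flow this is $\phi-\phi_\infty$.

\begin{theorem}\label{vortthm}
If such a solution exists on $[0,T)$, then:
\[
 T\le\frac{a+\Gamma}P+\frac{\bar r}{\sqrt P},
\]
where $a=\max\{0,-\min_{M_0}\psi(0,\cdot)\}$ and $\bar r$ is as in Theorem
\ref{mainthm}.
\end{theorem}

\begin{proof}
The axis and the meridian are material curves. By \eqref{euler}, the integral of
$\upsilon$ along a material arc changes at a rate equal to the difference of
$\frac12|u|^2-p$ at its ends. Sending the first end to infinity gives
$D_t\psi=\frac12|u|^2+P$ on $M_t$, and so:
\begin{equation}
 \psi\ge Pt-a.\label{psibd}
\end{equation}

Fix $t$. Let $h$ be harmonic in $\D_t$, equal to $1$ on $\pa\C_t$, and tend to
zero at infinity. The flux of $-\nabla h$ out of the cavity is $\capa\C_t$.
Since $\Omega_t$ is simply connected, there is a function $\Psi$ with:
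\[
 d\Psi=-\sigma\,\pa_zh\,d\sigma+\sigma\,\pa_\sigma h\,dz
\]
which vanishes on the upper axis. Along $M_t$ we have
$d\Psi=\sigma|\nabla h|\,ds\ge0$, where $s$ is arclength. On the lower axis
$\Psi$ therefore equals $\Psi_*=\capa\C_t/2\pi$. Moreover
$\Psi=\frac12\Psi_*(1-z/|x|)+o(1)$ at infinity, and $\Psi$ solves the elliptic
equation
$\pa_\sigma(\sigma^{-1}\pa_\sigma\Psi)+\pa_z(\sigma^{-1}\pa_z\Psi)=0$. By the
maximum principle, $0\le\Psi\le\Psi_*$.

Since $\div u=0$ and
$d\Psi\wedge\upsilon=-\sigma\,u\cdot\nabla h\,d\sigma\wedge dz$, we have:
\[
 -V'=\int_{\pa\C_t}u\cdot N=\int_{\D_t}u\cdot\nabla h
 =-2\pi\int_{\Omega_t}d\Psi\wedge\upsilon.
\]
We apply Stokes' theorem to $(\Psi-\Psi_*)\upsilon$. The lower axis and large
semicircles contribute nothing. If $x_+$ is the upper end of $M_t$, the upper
axis contributes $-\Psi_*\psi(x_+)$, and the meridian contributes
$\Psi_*\psi(x_+)-\int_{M_t}\psi\,d\Psi$. Hence:
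\[
 -V'=2\pi\int_{M_t}\psi\,d\Psi-2\pi\int_{\Omega_t}(\Psi_*-\Psi)\,d\upsilon
 \ge\big(\min_{M_t}\psi-\Gamma\big)\capa\C_t.
\]
By \eqref{psibd} and \eqref{isocap}, we get $rr'\le-(Pt-a-\Gamma)$ for
$t>(a+\Gamma)/P$. As in Lemma \ref{extlem}, $K+PV$ is conserved. So \eqref{ode}
holds with $a+\Gamma$ in place of $a$, and the theorem follows.
\end{proof}

\appendix
\section{Lipschitz boundaries}

The two facts below are immediate for smooth solutions. We check them under the
hypotheses of Definition \ref{soldef}.

\begin{lemma}\label{pathlem}
If $x\in\pa\D_t$, there is a $C^1$ path $X(s)\in\pa\D_s$, $0\le s\le t$, with
$X(t)=x$ and $X'(s)=u(s,X(s))$.
\end{lemma}
\begin{proof}
In a coordinate patch, let $w(s,x')=u(s,x',\eta(s,x'))$, and let $\eta^\ve$ be a
mollification of $\eta$ in $(s,x')$. Since $w$ is continuous and $\nabla\eta$ is
bounded, the kinematic condition implies that:
\[
 \pa_s\eta^\ve+w'\cdot\nabla\eta^\ve-w_d\longrightarrow0
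\]
locally uniformly for $s>0$. By Peano's theorem, the equation
$\frac{d}{ds}Y=w'(s,Y)$ has a solution through any given point. Applying the
chain rule to $\eta^\ve(s,Y(s))$ and letting $\ve\to0$ gives
$\frac d{ds}\eta(s,Y(s))=w_d(s,Y(s))$. So $X=(Y,\eta(s,Y))$ is a local solution
which lies on the boundary. Since $\pa\D\cap\{s\le t\}$ is compact and $u$ is
bounded there, it extends backward to $s=0$.
\end{proof}

\begin{lemma}\label{translem}
Let $f$, $F$ and $H$ be continuous on $\overline\D$ with bounded support in $x$,
and suppose that $\pa_tf+\div(fu+F)=H$ in the sense of distributions in $\D$.
Then for $0\le t_1<t_2<T$:
\[
 \int_{\D_{t_2}}f-\int_{\D_{t_1}}f
 =\int_{t_1}^{t_2}\Big(\int_{\D_t}H-\int_{\pa\D_t}F\cdot N\Big)\,dt.
\]
The same formula holds on $\D_t\cap B_\rho$ if the sphere $|x|=\rho$ stays in
the liquid, and in a container, with the usual flux through the sphere or the
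wall.
\end{lemma}
\begin{proof}
By continuity we may assume that $t_1>0$. By a partition of unity we may assume
that the vector field $(f,fu+F)$ is supported in the interior or in one
coordinate patch. In a patch, we evaluate it at $x-\ve e_d$ and mollify at a
much smaller scale. This gives smooth fields which, together with their
space-time divergences, converge uniformly on $\overline\D$ as $\ve\to0$. The
divergence theorem on the Lipschitz domain $\D\cap\{t_1<t<t_2\}$ therefore
applies. By the kinematic condition, $(1,u)$ is tangent to $\pa\D$ almost
everywhere, so only $F$ contributes to the flux through $\pa\D$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ben} T.~B. Benjamin, Hamiltonian theory for motions of bubbles in an
infinite liquid, \emph{J. Fluid Mech.} 181 (1987), 349--379.

\bibitem{BE} T.~B. Benjamin and A.~T. Ellis, The collapse of cavitation bubbles
and the pressures thereby produced against solid boundaries, \emph{Philos.
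Trans. Roy. Soc. London A} 260 (1966), 221--240.

\bibitem{CCFGG} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and
J.~G\'omez-Serrano, Finite time singularities for the free boundary
incompressible Euler equations, \emph{Ann. of Math.} 178 (2013), 1061--1134.

\bibitem{CL} D.~Christodoulou and H.~Lindblad, On the motion of the free surface
of a liquid, \emph{Comm. Pure Appl. Math.} 53 (2000), 1536--1602.

\bibitem{CEG} D.~C\'ordoba, A.~Enciso and N.~Grubic, Finite-time singularity
formation for angled-crested water waves, arXiv preprint, 2023.

\bibitem{Cou} D.~Coutand, Finite-time singularity formation for incompressible
Euler moving interfaces in the plane, \emph{Arch. Ration. Mech. Anal.} 232
(2019), 337--387.

\bibitem{CS07} D.~Coutand and S.~Shkoller, Well-posedness of the free-surface
incompressible Euler equations with or without surface tension, \emph{J. Amer.
Math. Soc.} 20 (2007), 829--930.

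\bibitem{CS14} D.~Coutand and S.~Shkoller, On the finite-time splash and splat
singularities for the 3-D free-surface Euler equations, \emph{Comm. Math.
Phys.} 325 (2014), 143--183.

\bibitem{Gav} A.~V. Gavrilov, A steady Euler flow with compact support,
\emph{Geom. Funct. Anal.} 29 (2019), 190--197.

\bibitem{Gin} D.~Ginsberg, On the breakdown of solutions to the incompressible
Euler equations with free surface boundary, \emph{SIAM J. Math. Anal.} 53
(2021).

\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru and M.~A. Taylor, Sharp Hadamard
local well-posedness, enhanced uniqueness and pointwise continuation criterion
for the incompressible free boundary Euler equations, \emph{Ann. PDE} 11
(2025), arXiv:2309.05625.

\bibitem{Lin} H.~Lindblad, Well-posedness for the motion of an incompressible
liquid with free surface boundary, \emph{Ann. of Math.} 162 (2005), 109--194.

\bibitem{LY1} T.~Luo and S.~Yang, Cavity collapse and kinetic energy
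concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.

\bibitem{LY2} T.~Luo and S.~Yang, Cavity collapse and vorticity gradient blow-up
in free-boundary Euler flow, arXiv:2611.16868.

\bibitem{Maz} V.~Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011,
Chapter 2.

\bibitem{Mil} J.~W. Miles, On the collapse time of a closed cavity, \emph{J.
Fluid Mech.} 25 (1966), 743--760.

\bibitem{PC} M.~S. Plesset and R.~B. Chapman, Collapse of an initially spherical
vapour cavity in the neighbourhood of a solid boundary, \emph{J. Fluid Mech.} 47
(1971), 283--290.

\bibitem{PS} G.~P\'olya and G.~Szeg\H{o}, \emph{Isoperimetric Inequalities in
Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Ray} Lord Rayleigh, On the pressure developed in a liquid during the
collapse of a spherical cavity, \emph{Philos. Mag.} 34 (1917), 94--98.

\bibitem{Sid14} T.~C. Sideris, Spreading of the free boundary of an ideal fluid
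in a vacuum, \emph{J. Differential Equations} 257 (2014), 1--14.

\bibitem{Sid17} T.~C. Sideris, Global existence and asymptotic behavior of
affine motion of 3D ideal fluids surrounded by vacuum, \emph{Arch. Ration. Mech.
Anal.} 225 (2017), 141--176.

\bibitem{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao and Y.~Zheng, Local well-posedness and
break-down criterion of the incompressible Euler equations with free boundary,
\emph{Mem. Amer. Math. Soc.} 270 (2021).

\bibitem{Wu} S.~Wu, Well-posedness in Sobolev spaces of the full water wave
problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999), 445--495.

\end{thebibliography}

\end{document}
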